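\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ul}{\mathcal U_{\mathfrak l}}
\newcommand{\Us}{\mathcal U_{\mathrm{ss}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sV}{\mathsf V}
\newcommand{\sv}{\mathsf v}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle\lambda\rangle}
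\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\id}{id}

\title{An Atiyah--Singer Index Theorem for the Irreducible Quantum Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An elliptic theory is developed for the Heckenberger--Kolb calculi of all irreducible quantum flag manifolds, for every $0<q<1$. A differential operator with arbitrary polynomial coefficients is given a principal symbol on a quantum cosphere bundle. It is shown that the operator is Fredholm exactly when its symbol is invertible, and the index is computed from the symbol by a formula of Atiyah--Singer type. No invariance under the quantum group is assumed.
\end{abstract}

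\section{Introduction}

The homogeneous spaces of Drinfeld--Jimbo quantum groups are expected to behave like manifolds, and much work has gone into making this precise within Connes' noncommutative geometry \cite{Co1}. The evidence is strongest for the irreducible quantum flag manifolds, which carry the de Rham complex of classical size found by Heckenberger and Kolb \cite{HK1,HK2}; see \cite{Ta} for a recent description. After the spectral triple of D\c{a}browski and Sitarz on the Podle\'s sphere \cite{DS}, Dirac operators for these calculi were constructed by Kr\"ahmer \cite{Kr} and by Kr\"ahmer and Tucker-Simmons \cite{KTS}.

Their analysis has advanced example by example. Compactness of the resolvent was proved for the quantum projective spaces \cite{DDL,DD,DOS1}, for the Lagrangian Grassmannian of rank two \cite{Ma}, and for the $B_2$ quadric by D\'iaz Garc\'ia, \'O Buachalla and Wagner \cite{DOW}, who record the conjecture that the eigenvalues always grow exponentially. The Laplacian on functions on the higher quadrics is treated in \cite{Di}, and Fredholm properties of twisted Dolbeault--Dirac operators in \cite{DOS2}.

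All of these results concern invariant operators. On a classical manifold the Dirac operator is one member of a large class, whose members are recognized by their symbols and whose indices are given by topology \cite{AS}. Parts of such a picture exist for quantum spaces. Connes found a cosphere bundle for an isospectral Dirac operator on $\mathrm{SU}_q(2)$ \cite{Co2}, see also \cite{SDLSV}. Algebras of differential and pseudodifferential operators are studied in \cite{Be,MY,Ro}, and longitudinal operators on the full flag manifold of $\mathrm{SU}_q(3)$ in \cite{VY}. We know of no Fredholm criterion or index formula in the literature for the general differential operators of a Heckenberger--Kolb calculus.

This paper supplies both, on every irreducible quantum flag manifold $M_q=G_q/L_q$. The cotangent fibre is replaced by a $q$-deformed Fock space, and its sphere at infinity by a C*-algebra $C(\mathbb S_q)$. A differential operator $P$ of order $m$ has a principal symbol $\sigma(P)$, which is a matrix over $C(\mathbb S_q)\ot C(G_q)$. We prove that $P$ is Fredholm from the $m$-th Sobolev space to $L^2$ if and only if $\sigma(P)$ is invertible, and that then
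\[
\ind P=\int_M\ch\big(\Ind\sigma(P)\big)\Td(M).
\]
Here $\Ind\sigma(P)\in K_0(C(M_q))\cong K^0(M)$ is the index of the symbol along the Fock fibres. Classically this operation inverts the Thom isomorphism, and the formula is the Atiyah--Singer theorem. The result holds for a whole C*-category of pseudodifferential operators. It also covers elliptic operators without a classical counterpart: on the Podle\'s sphere we exhibit a family of Beltrami operators with indices $1,-1,-3,\dots$

The proof rests on three observations. First, on the big Schubert cell the covariant derivative is the difference of a right and a left multiplication. For functions on quantum projective spaces this was noticed by Chu, Ho and Zumino \cite{CHZ}. Second, twisting by the $k$-th power of the positive line bundle multiplies the left term by $q^k$, so that the coefficients freeze as $k\to\infty$. This limit takes the place of Connes' tangent groupoid \cite{Co1}. It is a quantum relative of the Landau level asymptotics of Charles \cite{Ch}, and the fibrewise index goes back to Boutet de Monvel \cite{BdM}. Third, averaging over $G_q$ turns statements on the big cell into global ones.

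Section \ref{s2} fixes notation and lists the published results that we use. Section \ref{s3} contains Sobolev estimates and shows that the Dolbeault--Dirac operators are Fredholm. They later serve as test operators, and the estimate also yields their compact resolvent and exponential growth. The Fock space is constructed in Section \ref{s4} and the principal symbol in Section \ref{s5}. The main result is Theorem \ref{main} at the end of Section \ref{s6}, and the example follows it.

\section{Preliminaries}\label{s2}

Let $0<q<1$. Let $G$ be a simply connected compact simple Lie group with complexified Lie algebra $\mathfrak g$, highest root $\zeta$ and half-sum of positive roots $\delta$. Fix a simple root $\alpha_s$ with coefficient $1$ in $\zeta$. It is long, and we normalize $(\alpha_s,\alpha_s)=2$. Let $\varpi$ be its fundamental weight and $L$ the Levi subgroup obtained by omitting it. Put $M=G/L$ and $n=\dim_\C M$.

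The Hopf $*$-algebra $\cU=\cU_q(\mathfrak g)$ has generators $E_i,F_i,K_\mu$, with $K_i=K_{\alpha_i}$ and
\[
\Delta E_i=E_i\ot K_i+1\ot E_i,\qquad \Delta F_i=F_i\ot1+K_i^{-1}\ot F_i,\qquad E_i^*=K_iF_i .
\]
Let $\Us$ be generated by the $E_i,F_i,K_i^{\pm1}$ with $i\ne s$, and $\Ul$ by $\Us$ and all $K_\mu$. A superscript $L$ denotes $\Ul$-invariants, and $\Ul$-linear maps are called $L$-linear.

Let $\cO=\bigoplus_\lambda\cO_\lambda$ be the quantum coordinate algebra with its Peter--Weyl decomposition, $h$ its Haar state, and $\cH$ its completion for $\langle f,g\rangle=h(f^*g)$. Left multiplication and the left action $f\mapsto Xf$ of $\cU$ are $*$-representations. The norm closure $C(G_q)$ of $\cO$ is nuclear, with faithful Haar state and bounded counit. Right multiplication $R_f$ by $f\in\cO$ is bounded. If $f$ is a weight vector for both the left and the right action, then $R_f^*$ is a positive multiple of $R_{f^*}$, and $R_f$ is a positive multiple of $Jf^*J$, where $J$ is the modular conjugation. Put $B=\cO^L$ and let $C(M_q)$ be its closure. We write $B_l$ for the space of $\Us$-invariants of weight $l\varpi$ in $\cO$.

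For $X\in\cU$ and $Y\in\Ul$ set $X^Y=S(Y_{(1)})XY_{(2)}$. The elements $E_s$ and $E_s^*$ generate $n$-dimensional modules $\ft_+$ and $\ft_-=\ft_+^*$ for this action. The quantum tangent space is $\ft=\ft_+\oplus\ft_-$, and $\Ul\ft=\ft\,\Ul$. Computing $\Delta(E_s^Y)$ and $\Delta((E_s^*)^Y)$ for $Y\in\Us$ gives, for $X\in\ft_\pm$,
\begin{equation}\label{cop}
\Delta X=1\ot X+\sum X'\ot Y',\qquad X'\in\ft_\pm,\quad Y'\in K_s\,\Us .
\end{equation}
In particular,
\begin{equation}\label{leib}
X(fg)=f(Xg)+q^l(Xf)g,\qquad X\in\ft,\ f\in\cO,\ g\in B_l.
\end{equation}
The dual space $\fp=\fp_+\oplus\fp_-$ of $\ft$ is a left $\Ul$-module by $(Ye)(X)=e(X^Y)$. We fix an invariant inner product on it, and dual weight bases $X_i$ of $\ft$ and $e^i$ of $\fp$.

We use the following known results. Some sources work with the opposite coproduct, which replaces $\cO$ by its opposite algebra.

\medskip\noindent
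\textbf{(A)} \cite{HK1,Zw,KTS} The algebras $\cA_\pm$ generated by $\ft_\pm$ are graded, and multiplication $\cA_-\ot\cA_+\ot\Ul\to\cU$ is bijective. The algebra $\cA_+$ is Koszul and has the character of a symmetric algebra. Its quadratic dual $\Lambda$, generated by $\fp_+$, has the character of an exterior algebra.

Let $\cU_m=\sum_{i\le m}\ft^i\Ul$. This is the span of the words in the generators with at most $m$ letters $E_s,F_s$. Hence $\cU_m=\bigoplus_{i+j\le m}\cA_-^i\cA_+^j\Ul$.

\medskip\noindent
\textbf{(B)} \cite{Dr} The quantum trace of $\mathcal R_{21}\mathcal R$ over the module $V_\zeta$ is a central element $\mathcal C\in\cU$. It acts on $V_\lambda$ by $\gamma_\lambda=\sum_\mu q^{2(\lambda+\delta,\mu)}$, where $\mu$ runs through the weights of $V_\zeta$ with multiplicity.

The $\alpha_s$-coefficient of a difference of two such weights is at most $2$, so each $\mathcal R$-matrix contributes elements of $\cU_2$. With $\la:=q^{-(\lambda,\zeta)/2}$ we thus have
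\begin{equation}\label{cas}
\mathcal C\in\cU_4,\qquad \gamma_\lambda\ge\la^4 .
\end{equation}

\noindent
\textbf{(C)} Let $c\in B_1$ be the matrix coefficient $Y\mapsto\langle v_{w_0\varpi},Yv_\varpi\rangle$ of $V_\varpi$ between its lowest and highest weight vectors. If $f$ has weight $\nu$ for the left action and $\mu$ for the right action, the $\mathcal R$-matrix relations give
\begin{equation}\label{normal}
cf=\kappa(f)fc,\qquad c^*f=\kappa(f)fc^*,\qquad \kappa(f)=q^{(\varpi,\nu)-(w_0\varpi,\mu)}.
\end{equation}
Put $a=c^*c=cc^*\in B$. The representation of $C(M_q)$ on $\cH$ is a multiple of one irreducible representation $(\pi,H_\pi)$. The operator $\pi(a)$ is compact and injective, and its largest eigenvalue is simple. This combines the trace formula for $h$ in \cite{RY} with results of Soibelman and of Stokman and Dijkhuizen \cite{SD}, as stated in \cite[Section 2]{NT}. We rescale $c$ so that $\|a\|=1$.

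\medskip\noindent
\textbf{(D)} \cite[Sections 5 and 6]{NT} The algebras $C(M_q)$, $0<q\le1$, form a continuous field whose evaluation maps over compact intervals are $KK$-equivalences. Hence $K_0(C(M_q))\cong K^0(M)$. The group $K^0(M)$ is generated by homogeneous vector bundles \cite{Pi}.

\medskip
From now on $W,W'$ are finite-dimensional unitary $\Ul$-modules with integral weights. Put $\Gamma(W)=(W\ot\cO)^L$, and let $\cH_W$ be its closure in $W\ot\cH$. A \emph{bundle map} is an element $b\in\Hom(W,W')\ot\cO$ for which left multiplication $W\ot\cO\to W'\ot\cO$ is $L$-linear. Bundle maps form a $*$-category $\Mor(W,W')$, stable under tensoring on the left with identities.

Each $W$ is a summand of a $\cU$-module $V$, and the inverse of the corepresentation matrix of $V$ is a unitary bundle map from a trivial module to $V$. This has three consequences.
\begin{itemize}
\item $\Gamma(W)$ is a finitely generated projective right $B$-module. Its defining projection is continuous in $q$, so under (D) its class is that of $E_W=G\times_LW$.
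\item $\Gamma(W)\cO=W\ot\cO$. So every element of $\Hom(W,W')\ot\cO$ that maps $\Gamma(W)$ into $\Gamma(W')$ is a bundle map.
\item $(W\ot\cM)^L=\Gamma(W)\ot_B\cM^L$ for every $\Ul$-covariant left $\cO$-module $\cM$.
\end{itemize}
Let $W(k)$ be $W$ with the action of each $K_\mu$ multiplied by $q^{-k(\mu,\varpi)}$. Then $\Mor(W(k),W'(k))=\Mor(W,W')$ and $\Gamma(\C(k))=B_k$. Also $E_{W(k)}=E_W\ot\mathcal L^k$, where $\mathcal L=E_{\C(1)}$.

Finally, let $K=K_{2\delta_L}$, where $\delta_L$ is the half-sum of the positive roots of $L$. It implements $S^2$ on $\Ul$. For a unitary module $\cM$ we therefore have the \emph{rotation}
\[
r:(\cM\ot W)^L\to(W\ot\cM)^L,\qquad \sum m_i\ot w_i\mapsto\sum Kw_i\ot m_i .
\]
It is natural and multiplicative in $W$. It is also unitary. Indeed, let $W$ be irreducible with orthonormal basis $w_i$. By Schur's lemma the Gram matrix of the $m_i$ is a multiple of the transpose of $K^{-1}$, and $\operatorname{Tr}_WK=\operatorname{Tr}_WK^{-1}$.

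\section{Differential operators and Sobolev estimates}\label{s3}

The map $f\mapsto\sum_iX_if\ot e^i$ from $\cO$ to $\cO\ot\fp$ is $L$-linear. Applying it to the last factor of $\Gamma(W)$ and rotating, we obtain the covariant derivative
\[
\nabla=\nabla_++\nabla_-:\Gamma(W)\to\Gamma(\fp\ot W).
\]
On $B$ it is the differential of the Heckenberger--Kolb calculus. We give $M$ the complex structure for which $\nabla_+$ is the antiholomorphic part. Put
\[
J^m=\bigoplus_{i\le m}\fp^{\ot i},\qquad j^m=(1,\nabla,\dots,\nabla^m):\Gamma(W)\to\Gamma(J^m\ot W).
\]
Let $H^m(W)$ be the completion of $\Gamma(W)$ for the norm $\|j^mx\|$.

A \emph{differential operator of order at most $m$} is a map $P=b\,j^m$ with $b\in\Mor(J^m\ot W,W')$. By \eqref{cop}, $\nabla b-(1\ot b)\nabla$ is a bundle map for every bundle map $b$. So every operator built from bundle maps and $\nabla$ is of this form.

Since $\ft^*=\ft$, the formal adjoint of $\nabla$ is $(g\ot1)\nabla$ for an invariant bilinear form $g$ on $\fp$ that does not depend on $W$. Hence $\|\nabla^ix\|^2\le\|g\|\,\|\nabla^{i-1}x\|\,\|\nabla^{i+1}x\|$, and therefore
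\begin{equation}\label{int}
\|j^{m-1}x\|\le C_m\|x\|^{1/m}\|j^mx\|^{1-1/m},
\end{equation}
with $C_m$ independent of $W$. The operator $\nabla$ preserves the finite-dimensional spaces $\Gamma(W)_\lambda=(W\ot\cO_\lambda)^L$. In this section $\lesssim$ and $\asymp$ hide constants independent of $\lambda$.

\begin{lem}\label{sob}
For $x\in\Gamma(W)_\lambda$ we have $\|j^mx\|\asymp\la^m\|x\|$. In particular, $j^{m-1}$ is compact on $H^m(W)$.
\end{lem}
\begin{proof}
The $\alpha_s$-strings in $V_\lambda$ have highest weight at most $(\lambda,\zeta)$. By the formulas for $\cU_q(\mathfrak{sl}_2)$, the norms of $E_s$ and $E_s^*$ on a fixed weight space are therefore $\lesssim\la$. An element of $\ft$ is a sum of terms $YE_sY'$ and $YE_s^*Y'$ with $Y,Y'\in\Ul$. When such a term is applied to a component of $x$, all intermediate vectors lie in a fixed finite set of $\Ul$-types, on which $Y$ and $Y'$ are bounded. Thus $\|\nabla x\|\lesssim\la\|x\|$.

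On $\Gamma(W)$, an element $Y\in\Ul$ acting on $\cO$ can be replaced by $S(Y)$ acting on $W$. So elements of $\Hom(W,W')\ot\cU_m$ are bounded by a multiple of $\|j^mx\|$. Now \eqref{cas} and the upper bound give
\[
\la^4\|x\|\le\|\mathcal Cx\|\lesssim\|j^4x\|\lesssim\|x\|+\la^3\|\nabla x\|.
\]
This proves the case $m=1$. Iteration proves the rest.
\end{proof}

Following \cite{KTS}, let $\db$ be $\nabla_+$ on $\Gamma(\Lambda\ot W)$, followed by the multiplication $\fp_+\ot\Lambda\to\Lambda$. Then $\db^2=0$. Fix any graded invariant inner product on $\Lambda$ and put $D_W=\db+\db^*$. This operator has the form $b\,j^1$ with a constant $L$-linear map $b$. Let $D_W^+$ be its part from even to odd forms. The next proof refines the argument of Casselman and Osborne \cite{CO} by keeping track of orders.

\begin{prop}\label{dirac}
For all but finitely many $\lambda$ we have $\|D_Wx\|\asymp\la\|x\|$ on $\Gamma(\Lambda\ot W)_\lambda$. Hence $D_W^+$ is Fredholm from $H^1$ to $L^2$. Every Fredholm operator $\cH_{\Lambda^{\rm ev}\ot W}\to\cH_{\Lambda^{\rm odd}\ot W}$ that preserves the Peter--Weyl decomposition has index $\int_M\ch(E_W)\Td(M)$.
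\end{prop}
\begin{proof}
We may assume that $W$ is irreducible. Write $\Gamma(\Lambda^i\ot W)=\Hom_\cU(I_i,\cO)$, where
\[
I_i=\cU\ot_{\Ul}(\Lambda^i\ot W)^\vee=\cA_-\ot\cA_+\ot(\Lambda^i\ot W)^\vee
\]
and $\vee$ denotes the dual module. Then $\db$ is the transpose of a $\cU$-linear map $d:I_{i+1}\to I_i$. Up to the automorphism $K$ of $\Lambda$, this is the Koszul differential of $\cA_+$ tensored with identities. By (A), $I_\bullet$ resolves the highest weight module $\cA_-\ot W^\vee$, on which $\mathcal C$ acts by a scalar $\gamma$.

The submodules $I_i^{(p)}=\cU_p(\Lambda^i\ot W)^\vee$ are semisimple over $\Ul$, and $d$ is homogeneous of degree one in $\cA_+$. So $d$ maps $I_{i+1}^{(3)}$ onto the boundaries in $I_i^{(4)}$, with an $L$-linear section. We define $\cU$-linear maps $\eta_i:I_i\to I_{i+1}$ inductively, starting from $\eta_{-1}=0$. On the generators $(\Lambda^i\ot W)^\vee$, the map $\mathcal C-\gamma-\eta_{i-1}d$ takes values in the boundaries in $I_i^{(4)}$. Let $\eta_i$ be its composite with the section. Then $\mathcal C-\gamma=d\eta+\eta d$.

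The transpose $\eta'$ of $\eta$ is a matrix over $\cU_3$. By Lemma \ref{sob}, for $x\in\Gamma(\Lambda\ot W)_\lambda$,
\[
(\gamma_\lambda-\gamma)\|x\|^2=\langle\db^*x,\eta'x\rangle+\langle x,\eta'\db x\rangle\lesssim\la^3\|x\|\,\|D_Wx\| .
\]
With \eqref{cas} this gives the lower bound. The upper bound follows from Lemma \ref{sob}.

An operator as in the last assertion has index $\sum_\lambda\sum_i(-1)^i\dim\Gamma(\Lambda^i\ot W)_\lambda$. These dimensions do not depend on $q$, so the sum is the index of the classical Dolbeault complex of $E_W$. The Riemann--Roch theorem finishes the proof.
\end{proof}

The commutators of $D_W$ with $B$ are bundle maps, and $\dim\Gamma(\Lambda\ot W)_\lambda$ grows polynomially. Thus $D_W$ defines an even $0^+$-summable spectral triple over $B$, with the exponential growth conjectured in \cite{DOW}.

For $m\ge1$ let $\sV^m=j^m(j^{m*}j^m)^{-1/2}:\cH_W\to\cH_{J^m\ot W}$. We define the \emph{pseudodifferential operators of order zero} $\Psi(W,W')$ as the C*-category generated by the bundle maps and these isometries. The operator $P=b\,j^m:H^m(W)\to\cH_{W'}$ is unitarily equivalent to $b\,\sV^m\in\Psi(W,W')$.

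\section{The Fock space of the big cell}\label{s4}

By \eqref{normal} we may form the localization $\tO=\cO[a^{-1}]$, a $\Ul$-module algebra in which $c$ is invertible. Define $\theta_X\in\tO$, linearly in $X\in\ft$, by
\[
\theta_X=\frac{c^{-1}(Xc)}{1-q^2}\quad(X\in\ft_-),\qquad \theta_X=\frac{(c^*)^{-1}(Xc^*)}{1-q^{-2}}\quad(X\in\ft_+).
\]
Since $\ft_+c=0=\ft_-c^*$, the element $\theta=\sum_i\theta_{X_i}\ot e^i$ is invariant. Let $\Theta_\pm=\{\theta_X:X\in\ft_\pm\}$. These are $\Ul$-submodules, and $\theta_Xa=q^{\mp2}a\theta_X$ for $X\in\ft_\pm$. We have $\Theta_\pm^*=\Theta_\mp$, because $(Xf)^*=S(X)^*f^*$ and $S(X)=-\sum X'S(Y')$.

\begin{lem}\label{inner}
For $X\in\ft$ and $f\in\cO$, in the notation of \eqref{cop},
\[
Xf=f\theta_X-\sum\theta_{X'}(Y'f).
\]
\end{lem}
\begin{proof}
Let $X\in\ft_-$ and let $f$ be as in \eqref{normal}, so that $\kappa(Xf)=q^{-1}\kappa(f)$. Apply $X$ to $cf=\kappa(f)fc$, using \eqref{cop} on the left and \eqref{leib} on the right. This gives
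\[
c(Xf)+\sum(X'c)(Y'f)=\kappa(f)f(Xc)+q^2c(Xf).
\]
Now multiply by $c^{-1}$ and use $\kappa(f)c^{-1}f=fc^{-1}$. For $X\in\ft_+$ argue in the same way with $c^*\in B_{-1}$, which replaces $q^2$ by $q^{-2}$.
\end{proof}

Let $\cF=\bigoplus_d\cF_d$ be the algebra generated by $\Theta_-$, graded by degree. By Lemma \ref{inner}, $c^l\cF$ contains $\cU c^l=\cA_-c^l$. Also $(\cU c)^l=\cU c^l\cong V_{l\varpi}$. Hence $\cF$ is the increasing union of the spaces $c^{-l}(\cU c^l)$, and it has the character of the symmetric algebra of $\fp_+$.

Define operators on $\cF$ by
\[
Z_Xy=y\theta_X\quad(X\in\ft_-),\qquad Z_X(c^{-l}f)=c^{-l}(Xf)\quad(X\in\ft_+,\ f\in\cU c^l).
\]
The second definition is consistent because $\ft_+c=0$. The $\ft_+$-invariants of $\cU c^l$ are the multiples of $c^l$. So only the constants are killed by all $Z_X$ with $X\in\ft_+$. Lemma \ref{inner} gives the Wick rule
\begin{equation}\label{wick}
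y\theta_X\in Z_Xy+\Theta_+\tO,\qquad y\in\cF,\ X\in\ft_+ .
\end{equation}

By (C), $R_a=JaJ$ is injective and diagonalizable. The algebra $\tO$ acts from the right on the span of its eigenspaces. Let $\cV\subset\cH$ be the eigenspace for the eigenvalue $1$. It is stable under left multiplication and under $\Ul$.

\begin{lem}\label{fock}
There is an invariant graded inner product on $\cF$ for which $\xi\ot y\mapsto\xi y$ extends to a unitary $\cV\ot\overline\cF\to\cH$. We have $(\xi y)\theta_X=\xi(Z_Xy)$ for $X\in\ft$, and $\cV^L\cong H_\pi$ as a $C(M_q)$-module.
\end{lem}
\begin{proof}
Right multiplication by $\Theta_+$ multiplies eigenvalues of $R_a$ by $q^{-2}$, so $\cV\Theta_+=0$. Conversely, suppose that an eigenvector $\xi$ is killed by $\Theta_+$. Orthogonality of matrix coefficients gives $\sum_iw_ic_i^*c_i=1$, with $w_i>0$ and a weight basis $c_0=c,c_1,\dots$ of $\cU c$. For $i>0$ we have $c_i^*\in\Theta_+\tO$, so $\xi=w_0\,\xi a$. As this also holds on $\cV$, we get $w_0=1$ and $\xi\in\cV$.

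The formula $(\xi y)\theta_X=\xi(Z_Xy)$ now follows from \eqref{wick}. For $y\in\cF_d$, the adjoint of $R_y$ is right multiplication by an element of $\Theta_+^d$. Hence
\[
\langle\xi y,\xi'y'\rangle=\langle\xi,\xi'\rangle\,(y,y')
\]
for a graded positive semidefinite form on $\cF$. It is definite, because some word in the $Z_X$, $X\in\ft_+$, takes a given nonzero $y$ to a nonzero constant.

In an eigenspace of $R_a$ with eigenvalue $t<1$, a vector orthogonal to the range of $\Theta_-$ is killed by $\Theta_+$, and so vanishes. By downward induction on $t$, the map $\cV\ot\overline\cF\to\cH$ is onto.

By (C), the top spectral projection $e$ of $a$ is minimal in $B''\cong B(H_\pi)$. So $\cV^L=L^2(B)e\cong H_\pi$. Since $\Ul$ acts on $\cV^L\ot\cF$ through $\cF$ alone, the form is invariant.
\end{proof}

The map $Z=\sum_iZ_{X_i}\ot e^i:\cF\to\cF\ot\fp$ is $L$-linear. Put
\[
j^m_\cF=(1,Z,\dots,Z^m),\qquad \sv^m=j^m_\cF(j^{m*}_\cF j^m_\cF)^{-1/2}:\overline\cF\to\overline\cF\ot J^m .
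\]
Note that $j^{m*}_\cF j^m_\cF$ preserves each $\cF_d$. Let $\mathcal T$ be the C*-algebra generated by the compact operators $\cK(\overline\cF)$ and the matrix entries of all $\sv^m$. The \emph{quantum sphere} of the cotangent fibre is
\[
C(\mathbb S_q)=\mathcal T/\cK(\overline\cF).
\]
Let $\Psi_\infty(W,W')\subset\mathcal T\ot\Hom(W,W')\ot C(G_q)$ be the C*-category generated by the elements $1\ot b$, for bundle maps $b$, and $\sv^m\ot1$. Its elements are the operators \emph{with frozen coefficients}. The \emph{symbol} $[T]$ of $T\in\Psi_\infty$ is its image in $C(\mathbb S_q)\ot\Hom(W,W')\ot C(G_q)$. Symbols are $L$-equivariant, so they live on the quantum cosphere bundle $G_q\times_{L_q}\mathbb S_q$.

Let $\cE_W$ be the Hilbert $C(M_q)$-module $\bigoplus_d\overline{\Gamma(\cF_d\ot W)}$. It is preserved by the frozen operators, and it generates the $C(G_q)$-module $\overline\cF\ot W\ot C(G_q)$. So $\Psi_\infty$ acts faithfully on these modules. If $Q_d$ is the projection onto degrees $\le d$, then
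\begin{equation}\label{zero}
[T]=0\iff\|T(1-Q_d)\|\to0\iff T\in\cK(\cE_W,\cE_{W'}).
\end{equation}
An invertible symbol $[T]$ therefore has a Mishchenko--Fomenko index \cite{MF},
\[
\Ind[T]\in K_0(C(M_q))\cong K^0(M),
\]
namely the index of $T:\cE_W\to\cE_{W'}$. We call it the \emph{fibrewise index}.

Lemma \ref{fock} and a rotation give a unitary
\begin{equation}\label{id}
\cH_W=(W\ot\cV\ot\overline\cF)^L\cong(\overline\cF\ot W\ot\cV)^L=\cE_W\ot_\pi H_\pi .
\end{equation}
It takes a bundle map $b$ to $1\ot b$. By naturality and multiplicativity of $r$, it takes
\[
\nabla_\infty x:=r(x\theta)
\]
to $Z\ot1$. Since $\pi$ is faithful, \eqref{id} represents $\Psi_\infty$ faithfully on the spaces $\cH_W$. We use this identification from now on.

\begin{lem}\label{loc}
Let $T\in\Psi_\infty(W,W')$. If $T$ is compact on $\cH_W$, then $[T]=0$. If $[T]=0$, then $aT$ is compact on $\cH_W$.
\end{lem}
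\begin{proof}
By (C), $\pi(C(M_q))$ contains the compact operators. So every compact operator $\cH_W\to\cH_{W'}$ comes from $\cK(\cE_W,\cE_{W'})$, and the first claim follows from \eqref{zero}.

For the second claim it suffices to show that $aQ_d$ is compact. Embed $\Gamma(\cF_{\le d}\ot W')$ in a free module by a matrix over $\cO$. By \eqref{normal}, $a$ becomes a matrix with entries in $aB$, and $\pi(a)$ is compact.
\end{proof}

\section{Principal symbols}\label{s5}

Let $u$ be the phase of $R_c$. By \eqref{normal} it commutes with all left and right multiplications, and $u^k:\cH_W\to\cH_{W(k)}$ is unitary. For $k\ge0$ we use it to transport $\Gamma(W(k))$, $\nabla$, $j^m$ and $\sV^m$ from $W(k)$ to $W$. We call the results $\cD_k$, $\nabla_k$, $j_k$ and $\sV_k$, suppressing $m$ and $W$. Likewise $j_\infty$ is formed from $\nabla_\infty$, and its polar part is $\sV_\infty=\sv^m\ot1$.

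By Lemma \ref{inner}, on $\Gamma(W)$ we have
\[
\nabla=\nabla_\infty-\omega_W,\qquad \omega_W=\sum_i\sum Ke^i\ot S(Y_i')\ot\theta_{X_i'} .
\]
Here $\omega_W$ is a bundle map with coefficients in $\tO$. Since $Y_i'\in K_s\,\Us$, we have $\omega_{W(k)}=q^k\omega_W$. This gives the basic identity
\begin{equation}\label{basic}
\nabla_k=\nabla_\infty-q^k\omega_W\qquad\text{on }\cD_k .
\end{equation}
It is to be read in the direct product of the joint eigenspaces of $a$ and $R_a$, on which $\tO$ acts from both sides.

To pass from \eqref{basic} to polar parts we use a variant of the Baaj--Julg argument \cite{BJ}.

\begin{lem}\label{polar}
Let $j$ and $j'$ be closed densely defined operators with $j^*j\ge1$ and $j'^*j'\ge1$, and with polar parts $V$ and $V'$. Let $A$ and $\hat A$ be bounded operators from the source and target of $j$ to those of $j'$. Assume that $A\dom j\subset\dom j'$ and $A^*\dom j'\subset\dom j$. Put $N=j'A-\hat Aj$ and $N'=jA^*-\hat A^*j'$. Suppose that $N$ and $N'$ are compact for the graph norms, and that for some $0<\beta\le1$
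\[
\|Ny\|\le\epsilon\|y\|^\beta\|jy\|^{1-\beta},\qquad\|N'y\|\le\epsilon\|y\|^\beta\|j'y\|^{1-\beta}.
\]
Then $V'A-\hat AV$ is compact, with norm at most $C_\beta\,\epsilon$.
\end{lem}
\begin{proof}
Put $G=(t^2+j^*j)^{-1}$, $G'=(t^2+j'^*j')^{-1}$ and $\tau=(1+t^2)^{1/2}$. A computation with quadratic forms gives $G'A-AG=(N'G')^*jG-(j'G')^*NG$. Hence
\[
j'G'A-\hat AjG=\big(N'(j'G')^*\big)^*jG+\big(1-j'(j'G')^*\big)NG ,
\]
which is compact. We have $\|G\|\le\tau^{-2}$ and $\|jG\|\le\tau^{-1}$, the same bounds for $G'$, and $0\le j'(j'G')^*\le1$. So $\|NG\|\le\epsilon\tau^{-1-\beta}$ and $\|N'(j'G')^*\|\le\epsilon\tau^{-\beta}$. The displayed operator thus has norm at most $2\epsilon\tau^{-1-\beta}$. Now use the strongly convergent formula $V=\frac2\pi\int_0^\infty jG\,dt$ and its analogue for $V'$.
\end{proof}

Let $\fA(W,W')$ be the C*-category of families $T=(T_k)_{0\le k\le\infty}$, with the supremum norm, generated by the constant families of bundle maps and the families $(\sV_k)$ for all $m$ and $W$. Evaluation at $0$ maps $\fA$ onto $\Psi$. Evaluation at $\infty$ maps it onto $\Psi_\infty$.

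\begin{lem}\label{compare}
For $T\in\fA$, the operator $a(T_k-T_\infty)$ is compact for every $k$, and its norm tends to $0$ as $k\to\infty$.
\end{lem}
\begin{proof}
We have $\nabla_\infty b=(1\ot b)\nabla_\infty$ for bundle maps $b$ with coefficients in $\tO$. Iterating \eqref{basic} and inverting a triangular system, we get on $\cD_k$
\[
j_k=(1+q^kn_k)j_\infty,\qquad j_\infty=(1+q^kn_k')j_k .
\]
Here $n_k$ and $n_k'$ are bundle maps with coefficients in $\tO$ that depend polynomially on $q^k$. They are strictly triangular: a component of order $i$ of the output involves only components of order $<i$ of the input. Choose a power $A_0$ of $a$ such that $A_0n_k'$ and $n_kA_0$ have coefficients in $\cO$. These operators are then bounded uniformly in $k$. Put $A=A_0^3$.

Each component of $j_\infty$ shifts the Fock degree by a fixed amount. So the domain of its closure consists of all $y\in\cH_W$ with $j_\infty y\in L^2$, and it is the orthogonal sum of its homogeneous parts. As $a$ commutes with $j_\infty$, the second identity shows that $A_0$ maps $\dom j_k$ boundedly into $\dom j_\infty$. It also gives
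\[
N:=j_\infty A-Aj_k=q^kAn_k'j_k .
\]

The space $A_0\cD_k$ is dense in $\cH_W$ and stable under $R_a$. The operator $R_a$ is self-adjoint for the graph norm of $j_\infty$, and its eigenspaces are the homogeneous parts. On each of them the graph norm is equivalent to the $L^2$-norm. Hence $A_0\cD_k\subset\cD_k$ is a core for $j_\infty$. The first identity now shows that $A_0$ maps $\dom j_\infty$ boundedly into $\dom j_k$, and that
\[
N':=j_kA-Aj_\infty=q^kn_kAj_\infty .
\]

Both $N$ and $N'$ involve only derivatives of order $<m$. Inequality \eqref{int} holds for $j_k$ uniformly in $k$. It holds for $j_\infty$ by the same proof, since $\Theta_\pm^*=\Theta_\mp$. So the estimates of Lemma \ref{polar} hold with $\beta=1/m$ and $\epsilon=O(q^k)$.

The operator $N$ is compact by Lemma \ref{sob}. For $y\in\dom j_\infty$ we have
\[
N'y=q^k(n_kA_0)(A_0+q^kA_0n_k')\,j_k(A_0y).
\]
This involves only the derivatives of order $<m$ of $A_0y\in\dom j_k$, so $N'$ is compact as well.

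Apply Lemma \ref{polar} in both directions, and recall that $\sV_\infty$ commutes with $a$. We find that $A(\sV_k-\sV_\infty)$ and $A(\sV_k^*-\sV_\infty^*)$ are compact, with norm $O(q^k)$. Since $a$ is a norm limit of elements $\varphi(a)A$, the lemma holds for the generators and their adjoints.

If $T$ is a word in these, then $aT_\infty=\widetilde Ta$ with $\widetilde T$ bounded, by \eqref{normal}. The identity
\[
a(T_kT'_k-T_\infty T'_\infty)=a(T_k-T_\infty)T'_k+\widetilde Ta(T'_k-T'_\infty)
\]
extends the lemma to words, and continuity extends it to $\fA$.
\end{proof}

We now remove the factor $a$ by averaging. The regular corepresentation $\mathsf U\in M(C(G_q)\ot\cK(\cH))$ satisfies $\mathsf U^*(1\ot f)\mathsf U=\Delta f$ and commutes with the action of $\cU$. Conjugate by $\mathsf U$ on each $\cH_{W(k)}$, and apply $\Delta$ to the factor $C(G_q)$ of $\Psi_\infty$. This defines a coaction
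\[
\alpha:\fA\to C(G_q)\ot\fA,
\]
which acts by $\Delta$ on the coefficients of bundle maps and fixes the families $(\sV_k)$. We call a closed ideal $I$ \emph{invariant} if $(\varphi\ot\id)\alpha(I)\subset I$ for all bounded functionals $\varphi$. The following ideals are invariant:
\[
I_k=\{T:T_k\text{ compact}\},\qquad I_\infty=\{T:[T_\infty]=0\},\qquad I_{\rm null}=\{T:\lim_{k\to\infty}\|T_k\|=0\}.
\]

\begin{lem}\label{average}
If $I$ is invariant and $aT\in I$, then $T\in I$.
\end{lem}
\begin{proof}
The coaction descends to $\fA/I$. It stays injective because $(\varepsilon\ot\id)\alpha=\id$. So $\mathbb E=(h\ot\id)\alpha$ is faithful on $\fA/I$.

Let $x$ be the class of $T$ and put $b_p=(1-a)^p$. Then $b_px=x$ and $\|b_p\|\le1$. Moreover $b_p\to0$ in $\cH$, because $a$ is injective. Let $y$ be a polynomial in the generators and their adjoints. Then $\alpha(y)=\sum_if_i\ot y_i$ is a finite sum with $f_i\in\cO$, and
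\[
\mathbb E(y^*b_py)=\sum_{i,j}y_i^*\,\big((h(f_i^*\,\cdot\,f_j)\ot\id)\Delta b_p\big)\,y_j .
\]
Each functional $h(f_i^*\,\cdot\,f_j)$ vanishes on almost all $\cO_\lambda$. So the middle factors depend only on finitely many Peter--Weyl components of $b_p$, and they tend to $0$ in norm. Approximating $x$ by such $y$, we get $\mathbb E(x^*x)=\mathbb E(x^*b_px)\to0$. Hence $x=0$.
\end{proof}

\begin{prop}\label{ideals}
We have $I_k=I_\infty$ for all $k$. If $T_\infty=0$, then $\|T_k\|\to0$.
\end{prop}
\begin{proof}
If $T\in I_\infty$, then $aT\in I_k$ by Lemmas \ref{loc} and \ref{compare}. If $T\in I_k$, then $aT\in I_\infty$ by the same lemmas. If $T_\infty=0$, then $aT\in I_{\rm null}$ by Lemma \ref{compare}. In each case Lemma \ref{average} applies.
\end{proof}

We may therefore define the \emph{principal symbol} on $\Psi$ by $\sigma(T_0)=[T_\infty]$ for $T\in\fA$. For a differential operator $P=b\,j^m$ we put
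\[
\sigma(P)=\sigma(b\,\sV^m)=(1\ot b)([\sv^m]\ot1).
\]
By Lemma \ref{sob}, the components of $\sV^m$ of order $<m$ are compact. So $\sigma(P)$ depends only on the part of $b$ of order $m$. We call an operator \emph{elliptic} if its principal symbol is invertible.

\section{The index theorem}\label{s6}

Two more facts are needed. The first describes the ideal $I_\infty$ at $k=\infty$, and the second controls the dependence of the index on $k$.

\begin{lem}\label{onto}
$\Psi_\infty(W,W')$ contains $\cK(\cE_W,\cE_{W'})$.
\end{lem}
\begin{proof}
We identify an $L$-linear operator on $\cF$ with its tensor product with identities. The component of $\sv^1$ of order zero is $(1+Z^*Z)^{-1/2}$. It is compact on $\overline\cF$, by Lemma \ref{sob} and Proposition \ref{ideals}. So for each finite-rank spectral projection $e$ of $Z^*Z$, the operators $e$ and $Ze$ belong to $\Psi_\infty$. Every $\cF_{\le d}$ lies in the range of some such $e$.

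Let $Z_+$ be the $\fp_+$-component of $Z$. Its kernel is $\cF_0$, so functional calculus for $eZ_+^*Z_+e$ shows that $Q_0\in\Psi_\infty$. Hence $\Psi_\infty$ contains $\iota_d=(Q_0\ot1)Z_+^de$, with $e$ large. This $L$-linear map embeds $\cF_d$ in $\cF_0\ot\fp_+^{\ot d}$ and kills the other degrees. Every element of $\Mor(\cF_d\ot W,\cF_{d'}\ot W')$ thus has the form $\iota_{d'}^*(1\ot b)\iota_d$ for a bundle map $b$. These elements span a dense subspace of $\cK(\cE_W,\cE_{W'})$.
\end{proof}

\begin{lem}\label{poly}
Let $T\in\fA(W,W')$ with $[T_\infty]$ invertible. Then $T_k$ is Fredholm for all integers $k\ge0$, and $\ind T_k$ is a polynomial in $k$.
\end{lem}
\begin{proof}
The first claim follows from Proposition \ref{ideals}. For the second, regard $T_k$ as an operator $\cH_{W(k)}\to\cH_{W'(k)}$. We first show that
\begin{equation}\label{first}
R_gT_k-T_{k+l}R_g\ \text{ is compact for } g\in B_l,\quad k,\,k+l\ge0 .
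\end{equation}
Bundle maps commute with $R_g$. By \eqref{cop} and \eqref{leib}, $\|j^m(xg)-q^{lm}(j^mx)g\|$ is bounded by a multiple of $\|j^{m-1}x\|$. The adjoint $R_g^*$ is right multiplication by an element of $B_{-l}$, so it satisfies the corresponding estimate. Multiply one of the two jet operators by $q^{-|l|m}$, which does not change its polar part. Then Lemma \ref{polar} applies, by \eqref{int} and Lemma \ref{sob}, and proves \eqref{first} for $(\sV_k)$. Adjoints, products and limits give \eqref{first} in general.

In $K^0(M)$ we have $(1-[\mathcal L^{-1}])^{n+1}=0$. Fix $k\ge0$. By (D), we get
\[
\sum_i(-1)^i\binom{n+1}{i}[B_{-k-i}]=0\qquad\text{in }K_0(C(M_q)).
\]
List the numbers $k+i$ with these multiplicities, as $(k_\mu)$ for even $i$ and as $(k'_\nu)$ for odd $i$. After adding the same number of zeros to both lists, the completions of $\bigoplus B_{-k'_\nu}$ and $\bigoplus B_{-k_\mu}$ are isomorphic. The isomorphism is a matrix that is invertible over $C(G_q)$. By approximation we may take its entries $g_{\mu\nu}$ in $B_{k'_\nu-k_\mu}$.

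The antihomomorphism $f\mapsto Jf^*J$ turns this matrix into invertible operators
\[
\bigoplus_\mu\cH_{W(k_\mu)}\to\bigoplus_\nu\cH_{W(k'_\nu)},\qquad \bigoplus_\mu\cH_{W'(k_\mu)}\to\bigoplus_\nu\cH_{W'(k'_\nu)} .
\]
Their entries are right multiplications as in \eqref{first}. So they intertwine $\bigoplus T_{k_\mu}$ and $\bigoplus T_{k'_\nu}$ modulo compact operators, and these two sums have the same index. Thus the $(n+1)$-st difference of $k\mapsto\ind T_k$ vanishes.
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $M_q$ be an irreducible quantum flag manifold, with $0<q<1$.
\begin{enumerate}
\item[(a)] There is a unique $*$-functor
\[
\sigma:\Psi(W,W')\to C(\mathbb S_q)\ot\Hom(W,W')\ot C(G_q)
\]
with $\sigma(b)=1\ot b$ for bundle maps and $\sigma(\sV^m)=[\sv^m]\ot1$. Its kernel consists of the compact operators in $\Psi$.
\item[(b)] An operator $P\in\Psi(W,W')$, or a differential operator $P:H^m(W)\to\cH_{W'}$ of order at most $m$, is Fredholm if and only if it is elliptic.
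\item[(c)] If $P$ is elliptic, then
\[
\ind P=\int_M\ch\big(\Ind\sigma(P)\big)\Td(M).
\]
\end{enumerate}
\end{thm}
\begin{proof}
Part (a) is Proposition \ref{ideals}. Part (b) follows, because invertibility in a C*-subalgebra agrees with invertibility in the ambient algebra. For (c), choose $T\in\fA$ with $T_0=P$, or with $T_0=b\,\sV^m$ if $P=b\,j^m$. We show that
\begin{equation}\label{allk}
\ind T_k=\int_M\ch(\Ind[T_\infty])\ch(\mathcal L^k)\Td(M)
\end{equation}
for all $k\ge0$. By Lemma \ref{poly} both sides are polynomials in $k$, so it suffices to treat large $k$. Both sides are additive under direct sums and change sign under adjoints.

First write $D_W^+=b\,j^1$ and consider the family $\mathbf D_W=(b\,\sV_k)$. Its member at $0$ is Fredholm by Proposition \ref{dirac}, so its symbol is invertible. Its member at $k$ is then Fredholm, and it preserves the Peter--Weyl decomposition for $W(k)$. By Proposition \ref{dirac}, it has index $\int_M\ch(E_W)\ch(\mathcal L^k)\Td(M)$.

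Its member at $\infty$ is $t\ot1$, for an $L$-linear Fredholm operator
\[
t:\overline\cF\ot\Lambda^{\rm ev}\ot W\to\overline\cF\ot\Lambda^{\rm odd}\ot W .
\]
Every $\Ul$-type has finite multiplicity in these spaces. So the virtual module $\ker t-\operatorname{coker}t$ has the character of $\sum_i(-1)^i\cF\ot\Lambda^i\ot W$. This is the character of $W$, since $\cF$ and $\Lambda$ have the characters of the symmetric and exterior algebras of $\fp_+$. The fibrewise index is therefore $[\Gamma(W)]$, and \eqref{allk} holds for $\mathbf D_W$.

By (D), these classes generate $K_0(C(M_q))$. After adding suitable families $\mathbf D_{W_1}$ and $\mathbf D_{W_2}^*$ to $T$, we may assume that $\Ind[T_\infty]=0$. Let $W_0$ be the direct sum of $\C$ and the source and target modules of $T$, and let $I=I_\infty(W_0,W_0)$. By \eqref{zero} and Lemma \ref{onto}, evaluation at $\infty$ gives an exact sequence
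\[
0\to I'\to I\to\cK(\cE_{W_0})\to0 .
\]
The module $\cE_{W_0}$ is full, so $K_0(\cK(\cE_{W_0}))=K_0(C(M_q))$. By Proposition \ref{ideals}, $I'$ lies in the $c_0$-direct sum over $k$ of the compact operators on $\cH_{W_0}$.

The family $T$ is invertible modulo $I$, and so has an index class in $K_0(I)$. This class evaluates to $\ind T_k$ at $k$, and to $\Ind[T_\infty]=0$ at $\infty$. It therefore comes from $K_0(I')$. But a class in $K_0$ of a $c_0$-direct sum has only finitely many nonzero components. Hence $\ind T_k=0$ for large $k$. This proves \eqref{allk}, and $k=0$ gives (c).
\end{proof}

\begin{rem}
Let $G=\mathrm{SU}(2)$, so that $M_q$ is the standard Podle\'s sphere. The operators $Z_X$ are weighted shifts, with squared weights proportional to $q^{-2d}-1$. Hence $C(\mathbb S_q)=C(S^1)$. Consider the Beltrami operators
\[
P_t=\nabla_++t\,c^4\nabla_-:\Gamma(\C)\to\Gamma(\fp_+),\qquad t\in\C .
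\]
Their symbols are $\kappa_+\bar z\ot1+t\kappa_-z\ot c^4$, with nonzero constants $\kappa_\pm$. Put $t_0=|\kappa_+/\kappa_-|$. The element $c$ is normal, and $|c|^4$ has nonzero spectrum $\{q^{4d}:d\ge0\}$. So $P_t$ is elliptic exactly when $|t|q^{4d}\ne t_0$ for all $d\ge0$. For $q=1$ the spectrum is an interval, and ellipticity is lost for all $|t|\ge t_0$.

Suppose that $P_t$ is elliptic, and let $N$ be the number of $d$ with $|t|q^{4d}>t_0$. The frozen operator commutes with the spectral projections $e_d$ of $a$. On $e_d$ with $d<N$ it is homotopic to a unilateral shift, and on the complement to the adjoint shift. All modules $e_dB_l$ have the same class, since the $e_d$ are minimal projections and $c$ is invertible on them. Thus $\Ind\sigma(P_t)=[B]-2N[e_0B]$.

A multiple $f$ of $F_sc$ satisfies $f^*f=1-a$ and $ff^*=1-q^2a$. Left multiplication by $f$ therefore maps the completion of $B_1$ onto that of $B$, with kernel the completion of $e_0B_1$. So $[e_0B]=[B_1]-[B]$ is the class of a point, and Theorem \ref{main} gives
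\[
\ind P_t=1-2N .
\]
\end{rem}

\end{document}
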